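# The Hadamard quotient theorem for holonomic sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(a_n)$ and $(b_n)$ be sequences in a number field that satisfy linear recurrences with polynomial coefficients, with $b_n\ne0$. We prove that $a_n/b_n$ satisfies such a recurrence if and only if its first $N$ terms have a common denominator of size $\exp(N^{1+o(1)})$ or less. In particular it does so whenever its terms are $S$-integers. This extends the Pourchet–van der Poorten theorem from constant to polynomial coefficients. It proves, over number fields, Dimitrov's conjectures that a Hadamard quotient of $G$-series of finite height is a $G$-series, and that an integral Hadamard quotient of an algebraic series by a rational one is algebraic. We also prove that a holonomic sequence of height $o(n)$ has height $O(\log n)$.

## 1. Introduction

Put $k=\overline{\mathbb Q}\subset\mathbb C$. A sequence in $k$ is *holonomic* (P-recursive) if it satisfies a nontrivial linear recurrence with coefficients in $k[n]$. Equivalently, its generating series is D-finite.

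Let $K$ be a number field. For each place $v$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value. Every sum over places is weighted by $[K_v:\mathbb Q_v]/[K:\mathbb Q]$. For a finite family $\xi$ in $K$, with maximum norm $\|\xi\|_v$, put
$$h(\xi)=\sum_v\log^+\|\xi\|_v,\qquad h_{\mathbb P}(\xi)=\sum_v\log\|\xi\|_v\quad(\xi\neq0).$$
A series $\sum c_nz^n$ has *finite height* if $h(c_0,\dots,c_N)=O(N)$. A *$G$-series* is a D-finite series of finite height.

### Previous results

Pisot conjectured that if $a_n$ and $b_n$ satisfy recurrences with constant coefficients and $a_n/b_n$ is always an integer, then $a_n/b_n$ satisfies such a recurrence too. Van der Poorten proved this *Hadamard quotient theorem*, following Pourchet [Po, vdP, Ru]. Corvaja and Zannier [CZ] used the subspace theorem to treat quotients that are integral only infinitely often. Recent extensions [Q1, Q2] also concern constant coefficients.

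For polynomial coefficients, the following problems were posed.

* **Dimitrov [Di, Conjecture 1.1].** If $\sum a_nz^n$ is algebraic, $\sum b_nz^n$ is rational, and the $a_n/b_n$ lie in a finitely generated ring, then $\sum(a_n/b_n)z^n$ is algebraic. His Conjecture 1.8(iv) is a variant for quotients of finite height.
* **Dimitrov [Di, Conjecture 1.8(i)].** If the Hadamard quotient of two $G$-series has finite height, then it is a $G$-series.
* **Bellagh and Bézivin [BB].** Suppose each term of a quotient of holonomic sequences is a sum of $d$ elements of a finitely generated multiplicative group. Does the quotient satisfy a recurrence with constant coefficients?

André [An, VIII.1.3] proved the first statement for $b_n=n+1$, and Bézivin [Bé2] proved it under restrictions on $b_n$ and on the field. Dimitrov proved it, up to a polynomial factor, when $b_n$ has a dominant root at some place, and also in certain cases of very small height. He notes that the dominant root method extends to many cases of the second statement. Bellagh and Bézivin answered their question in special cases.

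### New results

Let $a,b$ be holonomic sequences in $K$ with all $b_n\ne0$, and put $c_n=a_n/b_n$. For a finite set $S$ of places, define
$$H_S(N)=\sum_{v\notin S}\ \max_{n\le N}\log^+|c_n|_v .$$
For $K=\mathbb Q$ and $S=\{\infty\}$, this is the logarithm of the least common denominator of $c_0,\dots,c_N$.

**Theorem 1.**

1. *If $c$ is holonomic, then $H_\emptyset(N)=O(N\log N)$.*
2. *If $c$ is not holonomic, then there is $\delta>0$ such that, for every finite $S$, we have $H_S(N)>N^{1+\delta}$ for infinitely many $N$.*

*In particular, if all $c_n$ are $S$-integers, then $c$ is holonomic.*

There is no dominant root hypothesis, and $a$ and $b$ may grow factorially.

**Corollary 2.** *Let $a,b,c$ be as above.*

1. *If $\sum c_nz^n$ has finite height, then it is a $G$-series.*
2. *If moreover $\sum a_nz^n$ is algebraic and $\sum b_nz^n$ is rational, then $\sum p(n)c_nz^n$ is algebraic for some nonzero $p\in\mathbb Q[x]$ with only rational roots.*
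3. *If $\sum a_nz^n$ is algebraic, $\sum b_nz^n$ is rational, and the $c_n$ lie in a finitely generated ring, then $\sum c_nz^n$ is algebraic.*
4. *If every $c_n$ is a sum of $d$ elements of a fixed finitely generated subgroup of $k^*$, then $\sum c_nz^n$ is rational.*

Parts 1, 2 and 3 prove Dimitrov's Conjectures 1.8(i), 1.8(iv) and 1.1 over number fields. Part 4 answers the question of Bellagh and Bézivin for algebraic numbers. We do not treat other ground fields or the other parts of Conjecture 1.8.

The proof also gives a height gap. Bell, Nguyen and Zannier [BNZ1] proved that a holonomic sequence of height $o(\log n)$ is eventually periodic. In [BNZ2] they sharpened the logarithmic bound and posed the problem of classifying the possible growth rates. We show that no rate lies strictly between $\log n$ and $n$.

**Theorem 3.** *Let $u$ be a holonomic sequence in $K$ with $h(u_n)=o(n)$. Then there is $t\ge1$ such that, on each residue class modulo $t$, $u_n$ is eventually a rational function of $n$. In particular $h(u_n)=O(\log n)$.*

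### Method

We start from two ideas in Granville's classification of linear division sequences [Gr].

The first is to regard a recurrence as a polynomial function and to explain divisibility of its values by factorization of that function. We replace his Laurent polynomial ring by a Picard–Vessiot ring.

The second is his Vandermonde argument [Gr, §§5, 9], which develops work of Bézivin–Pethő–van der Poorten and of Barbero. It shows that a prime dividing $r$ suitably placed terms of a recurrence of order $r$ must divide an explicit determinant.

Granville uses the Hadamard quotient theorem as an input. We use his ideas to prove it, in greater generality. Write a power of $a/b$ as $f/g$ with $f,g$ coprime. By the determinant argument, $J$ suitable terms $g(n+j)$ have a least common multiple whose logarithm is, roughly, $\gg Jn$. On the other hand, the locus $f=g=0$ has codimension two, so one polynomial of degree $O(\sqrt J)$ vanishes on $J$ of its translates. If the quotient is integral, the value of this polynomial is essentially a common multiple of the $g(n+j)$, and it is too small.

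The lower bound requires a height gap, proved in §3 with an interpolation determinant in the style of Laurent. The zero estimate is a difference analogue of Shidlovsky's lemma, and the places in $S$ are handled as in Runge's method. The proofs of Theorems 1 and 3 use neither the subspace theorem nor the classical quotient theorem.

## 2. Preliminaries

### Heights

Our heights do not change when $K$ is enlarged and $S$ is replaced by the places above it. We enlarge $K$ freely.

Suppose that nonzero vectors satisfy $w(n+1)=A(n)w(n)$ for $n\ge n_0$, where $A\in\mathrm{GL}_m(K(x))$. Then
$$\bigl|\log\|w(n+1)\|_v-\log\|w(n)\|_v\bigr|\le e_v(n),\qquad\text{where }\sum_ve_v(n)=O(\log n).\tag{1}$$
Consequently
$$h\bigl(w(n_0),\dots,w(N)\bigr)=O(N\log N),\qquad h_{\mathbb P}(w(n+1))-h_{\mathbb P}(w(n))=O(\log n).\tag{2}$$
The first bound proves part 1 of Theorem 1.

### Picard–Vessiot rings

Let $\mathcal S$ be the ring of $k$-valued sequences, where sequences that eventually agree are identified. It contains $k(x)$, with $x$ the sequence $(n)$. The shift $\sigma$ is an automorphism of $\mathcal S$.

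A *PV ring* is a subring $R=k(x)[Y,1/\det Y]$ of $\mathcal S$, where $Y\in\mathrm{GL}_m(\mathcal S)$ and $\sigma Y=AY$ for some $A\in\mathrm{GL}_m(k(x))$. A *PV domain* is a PV ring without zero divisors. We use the following standard facts; see [vdPS, Chapter 1 and Proposition 4.1] and [Wi, §§2–3].

* **(P1)** Any finitely many holonomic sequences lie in a PV ring $R$. Every element of a PV ring is holonomic, and its only $\sigma$-stable ideals are $0$ and the whole ring.
* **(P2)** For each PV ring $R$ there is $t\geq1$ such that, for every $i$, the image of $R$ under $u\mapsto(u(tn+i))_n$ is a PV domain.
* **(P3)** The difference Galois group $G$ of a PV domain $R$ is a connected linear algebraic group over $k$. Its fixed field in $\operatorname{Frac}R$ is $k(x)$, and $R\cong k(x)\otimes_kk[G]$.

**Lemma 4.** *Let $R$ be a PV domain.*

1. *If $u\in\operatorname{Frac}R$ and $\sigma u=\lambda u$ with $\lambda\in k^*$, then $u\in R$ and $u(n)=u_0\lambda^n$ for some $u_0\in k$.*
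2. *If $0\ne g\in R$ has minimal recurrence of order $r$, then $R$ contains $r$ solutions of that recurrence that are linearly independent over $k$.*
3. *$R$ is normal. For each nonzero $u\in\operatorname{Frac}R$ there are $\mu\ge1$ and $f,g\in R$ such that $u^\mu=f/g$ and no prime of height one contains both $f$ and $g$.*

*Proof.* (1) The ideal $\{w\in R:wu\in R\}$ is nonzero and $\sigma$-stable, so it contains $1$.

(2) The $k$-span of the orbit $Gg$ consists of solutions, so it has dimension $r'\le r$. By (1) the constants of $\operatorname{Frac}R$ are $k$, so a basis of this span has nonzero Casoratian. Hence a unique monic operator of order $r'$ over $\operatorname{Frac}R$ annihilates the span. This operator is $G$-invariant, so its coefficients lie in $k(x)$. Minimality gives $r'=r$.

(3) The group $G$ is smooth and $\operatorname{Pic}G$ is finite [KKLV, Proposition 4.5]. As a localization of $k[G][x]$, the ring $R$ is therefore normal with finite class group. Choose $g$ whose divisor is $\mu$ times the polar divisor of $u$, and put $f=u^\mu g$. ∎

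### A zero estimate

**Lemma 5.** *Let $w(n)\in k^m$ satisfy $q(n)w(n+1)=E(n)w(n)$ with $q(n)\ne0$ for $n\ge n_0$, where $q\in k[x]$ and $E$ is a matrix of polynomials of degree at most $e$. Let $\ell\in k[x]^m$ be a row vector of degree at most $L$. If $\ell(n)w(n)=0$ for $m(L+me+1)$ consecutive integers $n\ge n_0$, then $\ell(n)w(n)=0$ for all large $n$.*

*Proof.* Assume $\ell\neq0$. Put $\ell_0=\ell$ and $\ell_{i+1}(x)=\ell_i(x+1)E(x)$. Then $\ell_i(n)w(n)$ is a multiple of $\ell(n+i)w(n+i)$. Let $t\le m$ be maximal such that $\ell_0,\dots,\ell_{t-1}$ are independent over $k(x)$. Their span $V$ is stable under $\xi(x)\mapsto\xi(x+1)E(x)$.

These $t$ rows have a nonzero maximal minor of degree at most $m(L+me)$. So the given run contains an $n$ at which this minor is nonzero and $\ell_i(n)w(n)=0$ for all $i<t$. By Cramer's rule,
$$\xi(n)w(n)=0\quad\text{for every }\xi\in V\text{ that is regular at }n.$$
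This property passes from $n$ to $n+1$. Indeed, if $\xi\in V$ is regular at $n+1$, apply it to $\xi(x+1)E(x)$. The lemma follows by induction. ∎

Applying Lemma 5 to the vector of all monomials of a given degree gives the following.

**(Z)** *Let $y\in\mathcal S^m$ satisfy $\sigma y=Ay$ with $A\in\mathrm{GL}_m(k(x))$. There are constants $n_0$ and $C$ with this property. Let $\Lambda\ge2$, and let $F\in k[x][X_1,\dots,X_m]$ be homogeneous in $X$, of degree at most $\Lambda$ in $X$ and in $x$, with $F(x,y)\ne0$ in $\mathcal S$. Then any $\Lambda^C$ consecutive integers $\ge n_0$ include an $n$ with $F(n,y(n))\ne0$.*

## 3. The height gap

**Proposition 6.** *Let $R$ be a PV domain. Let $B=(\beta_1,\dots,\beta_r)^{\mathsf T}\in R^r$ have entries linearly independent over $k(x)$, and suppose that $\sigma B=EB$ with $E\in\mathrm{GL}_r(k(x))$. If $h_{\mathbb P}(B(n))=o(n)$, then $r=1$.*

Note that $B(n)\ne0$ for large $n$. We first show that, on short intervals, $B$ is very close to an exponential polynomial up to scaling. In the next lemma, $\|\cdot\|$ is the maximum norm on $\mathbb C^r$.

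**Lemma 7.** *There are $s\in\mathbb Q$, an integer $\rho\ge1$ and a finite set $\mathcal A\subset k^*$ with the following property. Put $U(n)=B(n)/n!^s$. For every $C_1\ge1$ there is $C_2$ such that, for every sufficiently small $\eta>0$, all $N\ge N_0(\eta)$, and $T=\lfloor\eta N\rfloor$, we have*
$$C_2^{-T}\le\frac{\|U(N+j)\|}{\|U(N)\|}\le C_2^T,\qquad\Bigl\|\frac{U(N+j)}{\|U(N)\|}-\sum_{\alpha\in\mathcal A}\pi_\alpha(j)\alpha^j\Bigr\|\le(C_2\eta)^T$$
*for $0\le j\le C_1T$. Here the $\pi_\alpha$ are vectors of complex polynomials of degree less than $\rho T$, depending on $N$ and $T$.*

*Proof.* **Normalization.** Each $\sigma^iB$ equals $E_iB$ for an $r\times r$ matrix $E_i$ over $k(x)$. A linear dependence among these matrices gives, after a shift, a scalar recurrence
$$\sum_{i=0}^\rho p_i(n)B(n+i)=0,\qquad p_i\in k[x],\quad p_0p_\rho\ne0.$$
The Perron–Kreuser theorem (see [MS, Theorem 1]) says that each scalar solution $u$ that is not eventually zero satisfies $0<\limsup|u_n/n!^s|^{1/n}<\infty$ for some $s\in\mathbb Q$. Take the largest $s$ that occurs among the entries of $B$. Then
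$$0<\limsup\|U(n)\|^{1/n}<\infty.\tag{3}$$
We have $\sum_i\tilde p_i(n)U(n+i)=0$, where
$$\tilde p_i(x)=x^{-e}p_i(x)\prod_{l=1}^i(x+l)^s,\qquad e=\max_i(\deg p_i+is).$$
The $\tilde p_i$ are holomorphic for $\operatorname{Re}x>0$. As $\operatorname{Re}x\to\infty$ they tend uniformly to limits $\chi_i\in k$, not all zero. Put $\chi(X)=\sum\chi_iX^i$, and let $\mathcal A$ be its set of nonzero roots.

**Growth.** Take a large $\lambda>1$, let $\theta\in\{\lambda,\lambda^{-1}\}$, and put $z_n=\|U(n)\|\theta^{-n}$. One of the numbers $|\chi_i|\theta^i$ exceeds twice the sum of the others. So there is $n_1$ such that
$$z_n\le\tfrac12\max_{0<|i|\le\rho}z_{n+i}\qquad(n\ge n_1).$$
From any index $\ge n_1$ we can therefore form a chain of indices, with steps of length at most $\rho$, along which $z$ at least doubles at each step. The chain stops only if it falls below $n_1$. Also, by (1), the ratios $z_{n+1}/z_n$ and $z_n/z_{n+1}$ are $n^{O(1)}$.

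For $\theta=\lambda$, the sequence $z$ is bounded by (3), so every chain stops. If $n'\ge n\ge n_1$, a chain from $n'$ must then meet $[n,n+\rho)$. Hence $z_{n'}\le n^{O(1)}z_n$.

For $\theta=\lambda^{-1}$, the sequence $z$ is unbounded by (3). Let $Z$ be its maximum on $[n_1-\rho,n_1)$. A chain starting where $z>Z$ never stops, and so tends to infinity. Such a chain exists, so every window $[n,n+\rho)$ with $n$ large contains an index where $z>Z$. A chain from that index meets every window $[n',n'+\rho)$ with $n'\ge n$. Hence $z_n\le n'^{\,O(1)}z_{n'}$.

Together these give, for large $N$,
$$N^{-O(1)}\lambda^{-|j|}\le\frac{\|U(N+j)\|}{\|U(N)\|}\le N^{O(1)}\lambda^{|j|}\qquad(|j|\le N/2).\tag{4}$$
This proves the first assertion.

**Approximation.** For an operator $\mathcal C=\sum_{i\ge0}f_i(x)\sigma^i$ with holomorphic coefficients, put
$$\|\mathcal C\|_\tau=\sum_i\sup_{\operatorname{Re}x\ge\tau}|f_i(x)|.$$
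This norm is submultiplicative. Cauchy's estimate, applied to the differences $f_i(x+l)-f_i(x)$, gives
$$\|\chi(\sigma)\mathcal C-\mathcal C\chi(\sigma)\|_{\tau+\Delta}\le C\Delta^{-1}\|\mathcal C\|_\tau,$$
where $C$ depends only on $\chi$.

We have $\chi(\sigma)U=\mathcal EU$ with $\mathcal E=\sum(\chi_i-\tilde p_i)\sigma^i$. Define
$$\mathcal C_0=1,\qquad\mathcal C_{t+1}=\mathcal C_t\mathcal E+\chi(\sigma)\mathcal C_t-\mathcal C_t\chi(\sigma).$$
By induction, $\mathcal C_t$ has order at most $\rho t$ and $\chi(\sigma)^tU=\mathcal C_tU$.

For large $N$ we have $\|\mathcal E\|_{N/4}\le\eta$. Move from $\tau=N/4$ to $\tau=N/2$ in $T$ steps of length $\Delta=N/(4T)\geq 1/(4\eta)$. This gives
$$\|\mathcal C_T\|_{N/2}\le\bigl((4C+1)\eta\bigr)^T.$$
Let $\chi_*$ be the monic polynomial obtained from $\chi$ by removing its roots at $0$, and let $\nu=\deg\chi_*\le\rho$. For small $\eta$, the last bound and (4) give
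$$\|(\chi_*(\sigma)^TU)(N+j)\|\le\eta^Te^{O(T)}\|U(N)\|\qquad(0\le j\le C_1T).$$
The implied constant is independent of $\eta$.

Let $\phi(j)$ be the solution of $\chi_*(\sigma)^T\phi=0$ that equals $U(N+j)$ for $0\le j<\nu T$. It is an exponential polynomial of the required shape. Moreover
$$\sum_{j\ge0}\bigl(U(N+j)-\phi(j)\bigr)X^j=\frac{X^{\nu T}}{\prod_\alpha(1-\alpha X)^T}\sum_{j\ge0}(\chi_*(\sigma)^TU)(N+j)X^j,$$
where $\alpha$ runs over the roots of $\chi_*$ with multiplicity. The coefficients of the first factor on the right are $e^{O(T)}$ up to degree $C_1T$. This proves the second assertion. ∎

*Proof of Proposition 6.* Suppose $r\ge2$.

**Step 1: a relation with exponential coefficients.** The group generated by $\mathcal A$ is finitely generated and abelian. So it has a finite nonempty subset $\Omega$ with $|\Omega\mathcal A|\le\frac54|\Omega|$: take its torsion subgroup times a large box.

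Put $T=\lfloor\eta N\rfloor$, $L=5\rho T$ and $W=2|\Omega|L$. Apply Lemma 5 to the vector $(\gamma^nB(n))_{\gamma\in\Omega}$. It gives a constant $C_1$, independent of $\eta$ and $N$, such that any sequence
$$\sum_{\gamma\in\Omega}\gamma^n\bigl(p_\gamma(n)\beta_1(n)+q_\gamma(n)\beta_2(n)\bigr),\qquad\deg p_\gamma,\ \deg q_\gamma<L,\tag{5}$$
that vanishes on $[N,N+C_1T]$ is zero in $\mathcal S$.

Consider the matrix with rows indexed by $0\le j\le C_1T$ and with the $W$ columns
$$\binom jl\gamma^j\beta_i(N+j)\qquad(0\le l<L,\ \gamma\in\Omega,\ i=1,2).$$
Suppose it has a nonzero $W\times W$ minor $\Delta$, on a set of rows $\mathcal R$. At every place,
$$\log|\Delta|_v\le\sum_{j\in\mathcal R}\log\|B(N+j)\|_v+C_vWT,$$
where the $C_v$ are independent of $\eta$ and $N$, and almost all are zero.

At the place $v_0$ given by $K\subset\mathbb C$ we can do better. Divide row $j$ by $(N+j)!^s\|U(N)\|$. By Lemma 7 the matrix becomes $M_0+M_1$, where $M_0$ has entries of size at most $e^{O(T)}$ and $M_1$ has entries of size at most $\eta^Te^{O(T)}$. The columns of $M_0$ lie in the span of the sequences $j^l\gamma^j$ with $l<6\rho T$ and $\gamma\in\Omega\mathcal A$. Hence
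$$\operatorname{rank}M_0\le6\rho T\cdot\tfrac54|\Omega|=\tfrac34W.$$
Expand the minor by multilinearity in the columns. Every nonzero term uses at least $W/4$ columns of $M_1$. Using also the lower bound in Lemma 7, we get
$$\log|\Delta|_{v_0}\le\sum_{j\in\mathcal R}\log\|B(N+j)\|_{v_0}+O(WT)+\tfrac14WT\log\eta.$$
The product formula, divided by $WT$, now gives
$$0\le\frac1T\max_{j\in\mathcal R}h_{\mathbb P}(B(N+j))+O(1)+\frac{\log\eta}{4[K:\mathbb Q]}.$$
The $O(1)$ is independent of $\eta$. Fix $\eta$ small and let $N\to\infty$. The first term tends to zero, which is a contradiction.

So, for these $\eta$ and large $N$, the columns are dependent. Thus some sequence (5), with polynomials not all zero, vanishes in $\mathcal S$. Since $\beta_1,\beta_2$ are independent over $k(x)$, we obtain a relation
$$\sum_{\gamma\in\Omega}e_\gamma\,\gamma^n=0\tag{6}$$
with coefficients $e_\gamma\in R$ not all zero.

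**Step 2: there is no such relation.** Consider all nontrivial relations (6) in which the $e_\gamma$ are forms of one common degree in $\beta_1,\dots,\beta_r$, with coefficients in $k(x)$. Choose one with the fewest nonzero terms. It has at least two, say for $\gamma_0$ and $\gamma_1$.

Multiply the shifted relation by $e_{\gamma_0}$, and subtract $\gamma_0\sigma(e_{\gamma_0})$ times the original relation. The result is a shorter relation of the same kind, so it is trivial. Thus $u=e_{\gamma_1}/e_{\gamma_0}$ satisfies $\sigma u=\lambda u$, where $\lambda=\gamma_0/\gamma_1\ne1$. By Lemma 4(1), $u\in R$ and $u(n)=u_0\lambda^n$ with $u_0\neq0$.

For the infinitely many $n$ with $e_{\gamma_0}(n)\ne0$, the number $u(n)$ is a ratio of two forms of equal degree in $B(n)$. For these $n$,
$$h(u_0\lambda^n)\ll h_{\mathbb P}(B(n))+\log n=o(n).$$
So $\lambda$ is a root of unity, of order $t$ say. Then $\prod_{\zeta^t=1}(u-\zeta u_0)=0$. As $R$ is a domain, $u$ is constant. This contradicts $\lambda\ne1$. ∎

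*Proof of Theorem 3.* By (P2), after passing to residue classes we may assume that $u$ lies in a PV domain. The $k(x)$-span of $1$ and the shifts of $u$ is finite-dimensional and $\sigma$-stable. Choose a basis $B$ from among these elements. Then $h_{\mathbb P}(B(n))=o(n)$, so the span has dimension one by Proposition 6. Thus $u\in k(x)$. ∎

## 4. Proof of Theorem 1

It remains to prove part 2. Suppose that $c$ is not holonomic. An interlacing of holonomic sequences is holonomic. So by (P2), after passing to a residue class, we may assume that $a,b$ lie in a PV domain $R$ and that $a/b\notin R$. It suffices to find $\delta>0$ such that $H_S(N)=O(N^{1+\delta})$ fails for every finite $S$.

### Set-up

Write $(a/b)^\mu=f/g$ as in Lemma 4(3). Then
$$f(n)=c_n^\mu g(n)\qquad\text{for large }n.\tag{7}$$
Since $R$ is normal and $a/b\notin R$, the element $g$ is not a unit. Let $r$ be the order of its minimal recurrence. If $r=1$, then $gR$ would be a nonzero proper $\sigma$-stable ideal. So $r\ge2$. Put
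$$B=(g,\sigma g,\dots,\sigma^{r-1}g)^{\mathsf T},\qquad\sigma B=EB,\quad E\in\mathrm{GL}_r(k(x)).$$
We shall show that a bound $H_S(N)=O(N^{1+\delta})$ forces $h_{\mathbb P}(B(N))=o(N)$, contrary to Proposition 6.

Let $g_1,\dots,g_r\in R$ be the solutions given by Lemma 4(2). Choose a finite-dimensional $\sigma$-stable $k(x)$-subspace of $R$ that generates $R$ as an algebra and contains $1,g,g_1,\dots,g_r$. Let $y=(y_1,\dots,y_m)^{\mathsf T}$ be a basis of it with $y_1=1$. Then $\sigma y=Ay$ with $A\in\mathrm{GL}_m(k(x))$.

Let $\sigma$ act on $\mathcal P=k(x)[X_1,\dots,X_m]$ by the graded automorphism
$$(\sigma F)(x,X)=F(x+1,A(x)X).$$
Then $(\sigma F)(y)=\sigma(F(y))$.

Let $\mathfrak p$ and $\mathfrak I$ be the homogeneous ideals spanned by the forms $F$ with $F(y)=0$ and with $F(y)\in fR+gR$, respectively. Put $d=\dim R$. By the choice of $f$ and $g$, the ring $R/(f,g)$ is zero or has dimension at most $d-2$. Since $y_1=1$, the theory of Hilbert polynomials gives, in large degree $D$,
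$$\dim\mathcal P_D/\mathfrak p_D\gg D^d,\qquad\dim\mathcal P_D/\mathfrak I_D\ll D^{d-2}.\tag{8}$$
Fix homogeneous generators $F_1,\dots,F_t$ of $\mathfrak I$, and write
$$F_i(y)=f\phi_i+g\psi_i,\qquad\phi_i,\psi_i\in R.\tag{9}$$

Enlarge $K$ so that all these fixed data are defined over it. Choose $n_0$ so that the fixed identities hold, and the fixed denominators do not vanish, at all integers $n\ge n_0$.

Let $J$ be a large integer. **The letter $\Lambda$ denotes a quantity bounded by $J^{O(1)}$, which may change from line to line.** The exponents depend only on the fixed data, and not on $N$ or $S$. Before applying (Z) we clear denominators. This costs only a product of $\Lambda$ forward shifts of fixed polynomials.

### Step 1: shifts in general position

We have $\sigma^jg=L_jB$, where
$$L_j(x)=(1,0,\dots,0)\,E(x+j-1)\cdots E(x).$$

*Claim. There is a set $\mathcal J\subset[0,\Lambda]$ of $J$ integers such that any $r$ of the rows $L_j$, $j\in\mathcal J$, are independent over $k(x)$.*

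Put $\omega(j)=(g_1(n_0+j),\dots,g_r(n_0+j))$. The $g_i$ satisfy the recurrence of $g$, so $\omega(j)$ is $L_j(n_0)$ times a fixed matrix. It therefore suffices to make any $r$ of the vectors $\omega(j)$ independent.

Choose the indices one at a time. Each set of fewer than $r$ vectors already chosen, including the empty set, is annihilated by a nonzero linear form on $k^r$. There are at most $J^r$ such sets. Evaluate the product of these linear forms at $(g_1,\dots,g_r)$. The result is nonzero, because $R$ is a domain and the $g_i$ are independent over $k$. By (Z), it is nonzero at $n_0+j$ for some $j$ that exceeds the previous index by at most $\Lambda$. Take this $j$ as the next index. The claim follows.

### Step 2: an auxiliary form

Let $D=\lceil C\sqrt J\,\rceil$, with $C$ a large constant. By (8), the subspace $\bigcap_{j\in\mathcal J}\sigma^j\mathfrak I_D$ of $\mathcal P_D$ has codimension $O(JD^{d-2})$. This is less than the codimension of $\mathfrak p_D$. Hence the system
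$$P=\sum_{i=1}^tQ_{ij}\,\sigma^jF_i\qquad(j\in\mathcal J)\tag{10}$$
has a solution in forms $P$ of degree $D$ and $Q_{ij}$ of degree $D-\deg F_i$, with $P(y)\ne0$.

Regard (10) as a homogeneous linear system in the coefficients of $P$ and the $Q_{ij}$. It has at most $\Lambda$ equations and unknowns. After clearing denominators, its entries are polynomials in $K[x]$ of degree at most $\Lambda$. By Cramer's rule, its solution space has a basis whose nonzero coordinates are, up to sign, minors of the system. Some basis vector has $P(y)\ne0$. So we may take all coefficients of $P$ and the $Q_{ij}$ in $K[x]$, of degree at most $\Lambda$.

Now let $N\ge J^\kappa$, where $\kappa$ is a large constant. Apply (Z) to the product of $P(y)$, the elements $\sigma^jg$ for $j\in\mathcal J$, and the $\binom Jr$ determinants from Step 1. This product is nonzero in $R$. We obtain an integer $n\in[N,N+\Lambda]$ at which none of these factors vanishes. For large $\kappa$, we have $n+j\le2N$ for all $j\in\mathcal J$.

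Specialize the system (10) at $x=n$. It has a solution over $K$ with $P(y(n))\ne0$, and its entries have joint height at most $\Lambda\log N$. Apply Cramer's rule again. We obtain forms $P,Q_{ij}\in K[X]$ that solve the specialized system, whose coefficients have joint height at most $\Lambda\log N$, and for which
$$\xi:=P(y(n))\ne0.$$
By (7), (9) and (10), for every $j\in\mathcal J$,
$$\xi=g(n+j)\sum_{i=1}^tQ_{ij}(y(n))\bigl(c_{n+j}^\mu\phi_i(n+j)+\psi_i(n+j)\bigr).\tag{11}$$

### Step 3: the product formula

Below, $\varepsilon_v$ denotes nonnegative numbers that are independent of $j$ and satisfy $\sum_v\varepsilon_v\le\Lambda\log N$.

Put $Y_v=\log\|y(n)\|_v\ge0$. By (2), $\sum_vY_v=O(N\log N)$. Each fixed element $u\in R$ is a polynomial in $y$. So (1) gives
$$\log|u(n+j)|_v\le O(Y_v)+\varepsilon_v\qquad(0\le j\le\Lambda).\tag{12}$$
For $j\in\mathcal J$ define
$$\lambda_{v,j}=\log\|B(n)\|_v-\log|g(n+j)|_v.$$
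These numbers have three properties.

**(a)** *For each $j$, we have $\sum_v\lambda_{v,j}=h_{\mathbb P}(B(n))$.* This is the product formula.

**(b)** *For each $v$, we have $\lambda_{v,j}\le\varepsilon_v$ for all but at most $r-1$ indices $j$.* Indeed, any $r$ of the equations $g(n+j)=L_j(n)B(n)$ can be solved for $B(n)$. The entries of all $\binom Jr$ inverse matrices have joint height at most $\Lambda\log N$. So among any $r$ indices, at least one satisfies $\log\|B(n)\|_v\le\log|g(n+j)|_v+\varepsilon_v$.

**(c)** *For all $v$ and $j$, we have $\lambda_{v,j}\le M_v$, where*
$$M_v=2DY_v+\log^+|\xi^{-1}|_v+\mu\max_{i\le2N}\log^+|c_i|_v+\varepsilon_v\ \ge0.$$
This follows from (11) and (12), since $D$ is large.

Since $h(\xi^{-1})=h(\xi)\le D\sum_vY_v+\Lambda\log N$, we have
$$\sum_{v\notin S}M_v\ll DN\log N+H_S(2N)+\Lambda\log N.\tag{13}$$

Discard the indices $j$ that are exceptional in (b) for some $v\in S$. There are at most $(r-1)|S|$ of them, so at least $J/2$ indices remain when $J$ is large. Sum (a) over the remaining indices. Use (b) for the non-exceptional pairs $(v,j)$, and (c) for the exceptional ones. This gives
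$$\frac J2\,h_{\mathbb P}(B(n))\le J\sum_v\varepsilon_v+(r-1)\sum_{v\notin S}M_v.$$
By (2), $h_{\mathbb P}(B(N))\le h_{\mathbb P}(B(n))+\Lambda\log N$. Now use (13) and $D\ll\sqrt J$, and enlarge $\kappa$ if necessary. For all large $J$ and all $N\ge J^\kappa$, we obtain
$$h_{\mathbb P}(B(N))\ll\frac{N\log N}{\sqrt J}+\frac{H_S(2N)}J+J^\kappa\log N.$$
Here $\kappa$ does not depend on $S$.

Take $J=\lfloor N^{1/(2\kappa)}\rfloor$ and $\delta=1/(4\kappa)$. If $H_S(N)=O(N^{1+\delta})$, then all three terms on the right are $o(N)$. Since $r\ge2$, this contradicts Proposition 6. ∎

## 5. Proof of Corollary 2

**Part 1.** We have $H_\emptyset(N)=O(N)$, so $c$ is holonomic by Theorem 1.

**Part 2.** Call a sequence *algebraic* if its generating series is algebraic. Algebraic sequences are stable under shifts and under multiplication by $n$ and by $\gamma^n$. Let $\mathcal M\subset\mathcal S$ be their $k(x)$-span.

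Let $R_0$ be the PV ring generated over $k(x)$ by the sequences $\gamma^{\pm n}$, where $\gamma$ runs over the characteristic roots of $b$. Then $b\in R_0$, and $\mathcal M$ is a $\sigma$-stable $R_0$-module.

By part 1, the $k(x)$-span $V$ of the shifts of $c$ has finite dimension $r$, and $\sigma V=V$. The ideal
$$\{u\in R_0:uV\subset\mathcal M\}$$
is $\sigma$-stable and contains the nonzero element $\prod_{i<r}\sigma^ib$. By (P1) it contains $1$. Hence $c\in\mathcal M$, so $p(n)c_n$ is algebraic for some monic $p\in k[x]$.

To remove the irrational roots of $p$ one at a time, it suffices to prove the following:

*If $F$ is a $G$-series, $\alpha\notin\mathbb Q$, and $\Phi=zF'-\alpha F$ is algebraic, then $F$ is algebraic.*

By the theorems of Chudnovsky and Katz (see [An, Chapters IV–VI]), the minimal differential operator $\mathcal L$ of a $G$-series $F$ is Fuchsian with rational exponents. Continue $F$ along a loop that fixes $\Phi$. This changes $F$ by a constant multiple of $z^\alpha$, and the change is also a solution of $\mathcal L$. Since $\alpha$ is not an exponent of $\mathcal L$ at $0$, the change is zero. The loops fixing $\Phi$ form a subgroup of finite index, so $F$ has finitely many branches. A solution of a Fuchsian equation with finitely many branches is algebraic.

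**Part 3.** The $c_n$ are $S$-integers for some finite $S$. We have $h(a_n)=O(n)$ by Eisenstein's theorem, and $h(b_n)=O(n)$. So $\log^+|c_n|_v=O(n)$ for $v\in S$, and $\sum c_nz^n$ has finite height. Thus part 2 applies, and it remains to remove the rational roots of $p$.

Suppose that $F$ has coefficients in a finitely generated ring and that $zF'-(u/w)F$ is algebraic, where $u\in\mathbb Z$ and $w\ge1$. Then $z^{-u}F(z^w)$ has algebraic derivative. André's theorem [An, VIII.1.3] says that a power series with algebraic derivative, and with coefficients in a finitely generated subring of a number field, is algebraic. Apply it after dropping the finitely many terms of negative degree. It follows that $F$ is algebraic. Induction on $\deg p$ completes the proof.

**Part 4.** The $c_n$ are $S$-integers for some finite $S$, so $c$ is holonomic by Theorem 1. Bézivin [Bé1] proved that a D-finite series is rational if each of its coefficients is a sum of boundedly many elements of a finitely generated multiplicative group. ∎

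## References

[An] Y. André, *G-functions and Geometry*, Vieweg, 1989.

[BB] A. Bellagh and J.-P. Bézivin, Quotients de suites holonomes, *Ann. Fac. Sci. Toulouse Math.* (6) 20 (2011), 135–166.

[Bé1] J.-P. Bézivin, Sur un théorème de G. Pólya, *J. reine angew. Math.* 364 (1986), 60–68.

[Bé2] J.-P. Bézivin, Quotients de fonctions entières et quotients de Hadamard de séries formelles, *Ann. Inst. Fourier* 39 (1989), 737–752.

[BNZ1] J. P. Bell, K. D. Nguyen and U. Zannier, D-finiteness, rationality, and height, *Trans. Amer. Math. Soc.* 373 (2020), 4889–4906.

[BNZ2] J. P. Bell, K. D. Nguyen and U. Zannier, D-finiteness, rationality, and height II: lower bounds over a set of positive density, arXiv:2205.02145.

[CZ] P. Corvaja and U. Zannier, Finiteness of integral values for the ratio of two linear recurrences, *Invent. Math.* 149 (2002), 431–451.

[Di] V. Dimitrov, A note on a generalization of the Hadamard quotient theorem, arXiv:1309.1920.

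[Gr] A. Granville, Classifying linear division sequences, arXiv preprint, June 2022.

[KKLV] F. Knop, H. Kraft, D. Luna and T. Vust, Local properties of algebraic group actions, in *Algebraische Transformationsgruppen und Invariantentheorie*, Birkhäuser, 1989, 63–75.

[MS] M. Mezzarobba and B. Salvy, Effective bounds for P-recursive sequences, *J. Symbolic Comput.* 45 (2010), 1075–1096.

[Po] Y. Pourchet, Solution du problème arithmétique du quotient de Hadamard de deux fractions rationnelles, *C. R. Acad. Sci. Paris* 288 (1979), 1055–1057.

[Q1] The quotient problem for linear recurrence sequences, arXiv:2605.05784.

[Q2] The quotient problem for multi-recurrence sequences, arXiv:2612.11408.

[Ru] R. Rumely, Notes on van der Poorten's proof of the Hadamard quotient theorem, in *Séminaire de Théorie des Nombres, Paris 1986–87*, Birkhäuser, 1988.

[vdP] A. J. van der Poorten, Solution de la conjecture de Pisot sur le quotient de Hadamard de deux fractions rationnelles, *C. R. Acad. Sci. Paris* 306 (1988), 97–102.

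[vdPS] M. van der Put and M. F. Singer, *Galois Theory of Difference Equations*, Lecture Notes in Math. 1666, Springer, 1997.

[Wi] M. Wibmer, Skolem–Mahler–Lech type theorems and Picard–Vessiot theory, arXiv:1203.1449.
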